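\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{clm}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem{THM}{Theorem}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\RM}{\textnormal{RM}}
\newcommand{\dist}{\textnormal{dist}}
\newcommand{\wt}{\textnormal{wt}}
\newcommand{\supp}{\textnormal{supp}}
\newcommand{\TV}{\textnormal{TV}}
\renewcommand{\Pr}{\mathbf{Pr}}

\begin{document}
\title{The list size of Reed-Muller codes at every radius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

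\begin{abstract}
How many codewords of a Reed-Muller code fit in a Hamming ball? For constant degree, the logarithm of this number was bounded by Kaufman, Lovett and Porat over $\F_2$ and by Bhowmick and Lovett over prime fields. For growing degree and vanishing rate, the known upper and lower bounds do not match, even for balls centered at a codeword.

Fix a prime $p$ and a radius $0<\rho<1-1/p$. We determine the logarithm of the list size up to a factor $1+o(1)$, for all degrees above a constant that depends on $p$ and $\rho$. When the rate tends to zero, it equals the largest dimension of a subcode supported on a $p\rho/(p-1)$ fraction of the coordinates. The same formula holds for the number of codewords of weight at most $\rho$.

When the degree is linear in the number $n$ of variables, the exponent is a singular function of the radius. For example, the binary code of degree $\gamma n$, $\gamma<1/2$, and dimension $D$ has $2^{(\gamma^{k-1}+o(1))D}$ words of weight at most $2^{-k}$, and no ball of that radius has a larger exponent. For sublinear degree we obtain the leading constant, and we confirm a conjecture of Kaufman and Lovett on the radii at which the order of growth changes.

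The main new tool is a container lemma for polynomials of linear degree. It shows that a negligible amount of information about a polynomial leaves almost each of its values either determined or uniform.
\end{abstract}

\section{Introduction}

A list decoder receives a word and must return every codeword within a prescribed distance of it. The first thing one wants to know about a code in this setting is how long the list can be. When the received word is itself a codeword, this is the question of the weight distribution. For Reed-Muller codes both questions are old; the second is Research Problem 15.1 of MacWilliams and Sloane \cite{MS}. This paper answers both on the exponential scale, over prime fields and for constant radius.

Fix a prime field $\F=\F_p$. Logarithms and entropies are to base $p$. The code $\RM(n,d)$ is the space $\calP_d(\F^n)$ of functions $\F^n\to\F$ given by polynomials of degree at most $d$. It has length $N=p^n$, dimension $D(n,d)$ and rate $R(n,d)=D(n,d)/N$. Weights and distances are normalized by $N$. Nonzero codewords have weight at least
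$$\de(d)=p^{-a}(1-b/p),\qquad\text{where } d=a(p-1)+b,\quad 0\le b<p-1,$$
and this is attained once $n>a$. We study
$$\ell(n,d,\rho)=\max_{g:\F^n\to\F}\big|\{f\in\calP_d(\F^n):\dist(f,g)\le\rho\}\big|,\qquad
W(n,d,\rho)=\big|\{f\in\calP_d(\F^n):\wt(f)\le\rho\}\big|.$$
Clearly $W\le\ell$. If $\rho\ge1-1/p$, then $W$ is at least a $1/(pN)$ fraction of the code, so the interesting radii are the smaller ones.

There is an easy way to fill a ball. The support $\supp(V)$ of a subcode $V$ is the set of points at which some member of $V$ is nonzero. If it has density $\sigma$, then the average weight in $V$ is $(1-1/p)\sigma$. So $\log W(n,d,(1-1/p)\sigma)$ is at least about
$$K(n,d,\sigma)=\max\{\dim V:\ V\subseteq\calP_d(\F^n)\text{ a subspace},\ |\supp(V)|\le\sigma N\}.$$
This quantity is the inverse of the generalized Hamming weight function, and it is known exactly \cite{Wei,HP}. We show that at vanishing rate nothing does substantially better.

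\subsection{Previous Work}

\paragraph{Constant degree.} Below the minimum distance the list size does not grow with $n$. Gopalan, Klivans and Zuckerman \cite{GKZ} proved this for $p=2$, extending the Goldreich-Levin theorem \cite{GL}, and Gopalan \cite{Gop} proved it for $d=2$. Bhowmick and Lovett \cite{BL} proved it for all $p$ and $d$. See \cite{BB,BL2} for non-prime fields and for large fields.

Beyond the minimum distance, Kaufman, Lovett and Porat \cite{KLP} showed for $p=2$ that $\log W$ and $\log\ell$ are $\Theta(n^{d-j})$ when $2^{-j-1}\le\rho<2^{-j}$ and $1\le j<d$. Bhowmick and Lovett \cite{BL} proved that $\log\ell=O(n^{d-j})$ for every $p$, whenever $\rho<\de(j)$ and $j\le d$. Neither result gives the leading constant. For odd $p$, Kaufman and Lovett \cite[Appendix A]{KL} conjectured that the exponent $d-j$, for $1\le j<d$, persists up to the radius $(1-1/p)\de(j-1)$. This radius is larger than $\de(j)$ unless $p-1$ divides $j-1$.

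\paragraph{Growing degree.} Let $p=2$, $d=\gamma n$ with $\gamma<1/2$, and $D=D(n,d)$. Abbe, Shpilka and Wigderson \cite{ASW} bounded $\log W(n,d,2^{-k})$ by a quantity with leading term $O(k^4\gamma^{k-1}D)$, for $\gamma<1/4$. Sberlo and Shpilka \cite{SS} improved this to $O(k\gamma^{k-1}D)$ and removed the restriction. For the number of words of bias at least $2^{-k}$, they proved the upper bound $(1-2^{-O(k)})D$ on the logarithm, together with a lower bound of the same shape, and pointed out the gap between the two. Other bounds for weights near $1-1/p$ appear in \cite{BHL,BGY,RS}.

At constant rate the best upper bounds come from Samorodnitsky's inequality \cite{Sam1,Sam2,HSS}, combined with the theorem of Kudekar et al.\ on erasures \cite{KKM}. The survey \cite{ASY} describes much of this work. We know of no earlier result that gives the exponent of $W$ or $\ell$ at a general radius for a linear degree $\gamma<1/2$.

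\subsection{Our Results}

Throughout, $0<\rho<1-1/p$ is fixed. We put
$$\sigma=\frac{p\rho}{p-1},\qquad\text{and define the integer $e\ge1$ by}\quad\de(e)\le\sigma<\de(e-1).$$
Let $s_0=2$ if $p=2$, and $s_0=3$ otherwise.

\begin{THM}\label{THM:main}
Let $d=d(n)\ge e+s_0$, and suppose that $R(n,d)\to0$. Then both $\log W(n,d,\rho)$ and $\log\ell(n,d,\rho)$ equal $(1+o(1))\,K(n,d,\sigma)$.
\end{THM}

Some lower bound on $d$ is needed. For $p=2$, $\rho=1/4$ and $d=e+1=2$, products of two linear forms give $\log W\ge2n-O(1)$, while $K=n$.

The next two theorems make the answer explicit. For $0<\alpha\le(p-1)/2$, let $\nu_\alpha$ be the distribution on $\{0,\ldots,p-1\}$ with mean $\alpha$ and $\nu_\alpha(i)$ proportional to $t^i$; this determines $t\in(0,1]$. Let
$$\Phi_\alpha(\sigma)=\Pr\Big[\sum_{i\ge1}a_ip^{-i}\ge1-\sigma\Big],\qquad a_1,a_2,\ldots\text{ independent with law }\nu_\alpha .$$
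The function $\Phi_\alpha$ is continuous and strictly increasing on $[0,1]$. It is the identity when $\alpha=(p-1)/2$. Otherwise its derivative vanishes almost everywhere, and for $p=2$ it is Lebesgue's singular function.

\begin{THM}\label{THM:linear}
Suppose that $d/n\to\alpha\in(0,(p-1)/2]$ and $R(n,d)\to0$. Then both $\log W(n,d,\rho)$ and $\log\ell(n,d,\rho)$ equal $(\Phi_\alpha(\sigma)+o(1))\,D(n,d)$.
\end{THM}

The condition on the rate is automatic when $\alpha<(p-1)/2$. Evaluating $\Phi_\gamma$ at $2^{1-k}$ and at $1-2^{-k}$ closes both gaps mentioned above, for constant $k$.

\begin{cor}
Let $p=2$, $d/n\to\gamma\in(0,1/2)$ and $D=D(n,d)$. For fixed $k\ge2$, the number of codewords of weight at most $2^{-k}$ is $2^{(\gamma^{k-1}+o(1))D}$. For fixed $k\ge1$, a uniform $f\in\calP_d(\F_2^n)$ satisfies
$$\Pr_f\big[\E_x(-1)^{f(x)}\ge2^{-k}\big]=2^{-((1-\gamma)^k+o(1))D}.$$
\end{cor}

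Let $\kappa$ be the number of reals in $[1-\sigma,1)$ whose base $p$ expansion has digit sum $e$. It is finite and positive (Lemma~\ref{lem:kappa}).

\begin{THM}\label{THM:sub}
\begin{enumerate}
\item[(a)] For every fixed $d\ge e+1$, both $\log W(n,d,\rho)$ and $\log\ell(n,d,\rho)$ are $\Theta(n^{d-e})$.
\item[(b)] There is $C=C(p,\rho)$ such that, for all $n$ and all $d\ge e+s_0$, both $\log W(n,d,\rho)$ and $\log\ell(n,d,\rho)$ lie within $C\cdot D(n,d-e-1)$ of $\kappa\cdot D(n,d-e)$.
\end{enumerate}
\end{THM}

The error in (b) is of lower order whenever $d=o(n)$. Part (a) applies to all radii $(1-1/p)\de(e)\le\rho<(1-1/p)\de(e-1)$. It supplies the upper bounds that were missing from the conjecture of Kaufman and Lovett; the other parts of that conjecture are proved in \cite{KL,BL}.

To cover all degrees we also record the answer at positive rate. Here the upper bound is not new: it is Samorodnitsky's bound, in its form for $\F_p$. We add a matching lower bound. Write $H_p(u)=u\log(p-1)-u\log u-(1-u)\log(1-u)$.

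\begin{THM}\label{THM:rate}
Suppose that $R(n,d)\to R\in(0,1]$, and let $u=\max(\rho,\,1-p^{R-1})$. Then both $\log W(n,d,\rho)$ and $\log\ell(n,d,\rho)$ equal $\big(\frac{\rho}{u}(H_p(u)-1+R)+o(1)\big)N$.
\end{THM}

\subsection{Proof overview}

All the difficulty is in the upper bounds. The idea is to pay for a small amount of information about a codeword $f$, after which each value $f(x)$ is either known or uniform. The uniform values disagree with $g$ a $1-1/p$ fraction of the time. So they occupy at most a $\sigma$ fraction of the points, and about $p^{K(n,d,\sigma)}$ possibilities remain for $f$.

\paragraph{Cheap information.} Suppose $d/n\to\alpha<(p-1)/2$. Make a random affine change of coordinates, and single out $k$ of the variables, where $k$ is a large constant. Split them into blocks. Almost every monomial of degree at most $d$ involves every block, and has degree about $\alpha k$ in these $k$ variables. We reveal the coefficients of all the other monomials. On each $k$-dimensional slice, $f-g$ is then known modulo a fixed code $C$. This code has tiny rate, and it vanishes on the set $Z$ of points that have a zero block.

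\paragraph{Every value is known or uniform.} Each point outside $Z$ lies on an $m$-dimensional flat whose other points are all in $Z$, where $m$ is large but much smaller than $k$. By the pigeonhole principle, we may choose $m$ and $k$ so that an $m$-flat predicts a value of $f-g$ about as well as a $k$-flat does. Given the values on $Z$, the remaining values are then close to independent, in the sense of entropy. Now resample $f-g$ within its coset of $C$. The change $c$ has too little entropy to say anything about a typical coordinate $y$. Hence the law at $y$ is almost invariant under adding $c(y)$. Over a prime field, this forces either $c(y)=0$ or an almost uniform law.

\paragraph{Sublinear degree.} Here the main term is much smaller than $D(n,d)$, and a different argument is required. For constant $d$ we start from the regular decomposition of \cite{BL}. We show that $f$ depends \emph{affinely} on the components of degree $d-e$, and that the coefficients span a subcode of degree $e$ with small support. An entropy inequality then carries the bound from finitely many degrees to all degrees.

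\paragraph{Origins of the ideas.} Describing a polynomial through its derivatives, which is what revealing coefficients amounts to, is the method of \cite{KLP,ASW,SS}. Ranks of restricted Reed-Muller codes were applied to bias in \cite{BHL,BGY}. Subspaces through a point are used to predict its value in \cite{AS}. The pigeonhole on entropy follows the pattern of \cite{Tao}, and the word ``container'' is borrowed from \cite{BMS,ST}.

\section{Preliminaries}

\subsection{Notation}
For $a\in\{0,\ldots,p-1\}^n$ write $|a|=\sum_ia_i$ and $\langle a\rangle=\sum_ia_ip^{-i}$. Let $M(n,d)$ be the set of $a$ with $|a|\le d$. The monomials $x^a$ with $a\in M(n,d)$ form a basis of $\calP_d(\F^n)$. We write $D$ for $D(n,d)$ when no confusion can arise. Total variation distance is denoted $\TV$.

The function $\de$ is decreasing. Multiplying two words of minimum weight in disjoint variables shows that
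\begin{equation}\label{eq:submult}
\de(i)\,\de(j)\ge\de(i+j).
\end{equation}

\subsection{Generalized Hamming weights}

The following is the formula of Wei ($p=2$) and of Heijnen and Pellikaan, written in terms of base $p$ expansions.

\begin{lem}[\cite{Wei,HP}]\label{lem:ghw}
For every $\tau\ge0$, \ $K(n,d,\tau)=|\{a\in M(n,d):\langle a\rangle\ge1-\tau\}|$.
\end{lem}

\begin{lem}\label{lem:lower}
$\log W(n,d,\rho)\ge K(n,d,\sigma)-n-1$.
\end{lem}
\begin{proof}
Let $V$ attain $K(n,d,\sigma)$. The number of nonzero values of a uniform $f\in V$ has mean $\mu=(1-1/p)|\supp(V)|\le\rho N$, and $\mu$ is a multiple of $1/p$. By Markov's inequality, this number exceeds $\mu$ with probability at most $\mu/(\mu+1/p)\le1-1/(pN)$.
\end{proof}

\begin{lem}\label{lem:kappa}
We have $1\le\kappa<\infty$, and $K(n,e,\sigma)\le\kappa$, with equality for large $n$. A sufficiently small increase in $\rho$ changes neither $e$ nor $\kappa$.
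\end{lem}
\begin{proof}
The largest number in $[0,1)$ with digit sum at most $j$ is $1-\de(j)$. In particular $\kappa\ge1$. Fix $\sigma_1\in(\sigma,\de(e-1))$. A number $v\in[1-\sigma_1,1)$ with digit sum at most $e$ has digit sum exactly $e$. If its last nonzero digit is in position $i$, then $v-p^{-i}\le1-\de(e-1)$, so $p^{-i}\ge\de(e-1)-\sigma_1$. Hence there are finitely many such $v$. All the assertions follow from this and Lemma~\ref{lem:ghw}.
\end{proof}

\begin{lem}\label{lem:digits}
Let $d/n\to\alpha\in(0,(p-1)/2]$, and let $a$ be uniform in $M(n,d)$. For each fixed $k$, the law of $(a_1,\ldots,a_k)$ tends to $\nu_\alpha^k$. Consequently $K(n,d,\tau)/D\to\Phi_\alpha(\tau)$ for every $\tau>0$. If $\alpha=(p-1)/2$, then $\log(1/R(n,d))=o(n)$.
\end{lem}
\begin{proof}
By Cram\'er's theorem, for every $\beta>0$,
$$\tfrac1m\ln D(m,\lfloor\beta m\rfloor)\to\Lambda(\beta):=\min_{0<u\le1}\big(\ln(1+u+\cdots+u^{p-1})-\beta\ln u\big).$$
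The function $\Lambda$ is differentiable, with $\Lambda'(\alpha)=-\ln t$ and $\Lambda((p-1)/2)=\ln p$. This gives the last assertion.

The sequence $j\mapsto D(m,j)$ is a convolution of log-concave sequences, so it is log-concave. Its logarithmic increments are therefore squeezed between difference quotients, and $D(m,j-1)/D(m,j)\to t$ whenever $j/m\to\alpha$. The probability that $(a_1,\ldots,a_k)=b$ is $D(n-k,d-|b|)/D(n,d)$, which is thus asymptotically proportional to $t^{|b|}$. Finally, the limiting law of $\langle a\rangle$ has no atoms, so Lemma~\ref{lem:ghw} gives the limit of $K/D$.
\end{proof}

\subsection{Nonclassical polynomials and rank}\label{sec:nonclassical}

This subsection is needed only for Theorem~\ref{THM:sub}. Let $\bar x\in\{0,\ldots,p-1\}^n$ be the integer representative of $x\in\F^n$. By \cite{TZ}, the nonclassical polynomials $h:\F^n\to\R/\Z$ of degree at most $d$ with $h(0)=0$ are the functions
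\begin{equation}\label{eq:nonclassical}
h(x)=\sum_{k\ge0}\ \sum_{0<|a|\le d-k(p-1)}\frac{c_{a,k}\,\bar x^a}{p^{k+1}}\pmod1,
\end{equation}
and the coefficients $c_{a,k}\in\{0,\ldots,p-1\}$ are unique. The \emph{depth} of $h$ is the largest $k$ that occurs. If the depth is $k$, then $h$ takes values in the group $U(h)=p^{-k-1}\Z/\Z$. We identify $\F$ with $p^{-1}\Z/\Z$, so that the terms with $k=0$ form an ordinary polynomial. Multiplication by $p$ does not raise the degree. It lowers the depth by one, or gives $0$ if the depth is $0$.

Let $\calH=(h_1,\ldots,h_c)$ be a tuple of nonzero nonclassical polynomials. Its \emph{rank} is the least $r$ for which some integer combination $\sum_i\lambda_ih_i$, with not all $\lambda_ih_i$ zero, is a function of $r$ nonclassical polynomials of degree less than $\max_i\deg(\lambda_ih_i)$. The rank does not decrease if we delete a member, replace a member $h$ by $ph\ne0$, or add unused variables.

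We quote three results. Lemmas~\ref{lem:reg} and~\ref{lem:equi} are from \cite{BFHHL}, and are also stated in \cite[Section 2.3]{BL}. All tuples in them have degree at most $d$.

\begin{lem}[{\cite[Corollary 3.3]{BL}}]\label{lem:weak}
For every $g:\F^n\to\F$ and $\eps>0$ there is a tuple $\calH_0$ of at most $\eps^{-2}$ members of $\calP_d(\F^n)$ with the following property. For every $f\in\calP_d(\F^n)$, some function $G$ satisfies $\dist(f,G(\calH_0))\le\dist(f,g)+\eps$.
\end{lem}

\begin{lem}\label{lem:reg}
For every nondecreasing function $r$ there is a function $C_r$, depending only on $p,d,r$, with the following property. Every tuple of length $c$ is a function of a tuple of length $c'\le C_r(c)$ and rank at least $r(c')$. If the original tuple has a subtuple of rank at least $r(C_r(c))+C_r(c)+1$, then the new tuple may be chosen to contain that subtuple.
\end{lem}

\begin{lem}\label{lem:equi}
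For every $\eps>0$ there is a nondecreasing function $r$, depending only on $p,d,\eps$, such that every tuple $\calH=(h_1,\ldots,h_c)$ of rank at least $r(c)$ has the following properties.
\begin{enumerate}
\item For uniform $x$, the law of $\calH(x)$ is within $\eps/2$ in total variation of the uniform law on $\prod_iU(h_i)$.
\item Let $\Gamma$ be any function such that $\Gamma(h_1,\ldots,h_c)$ has degree at most $d$. If each $q_i$ has degree and depth at most those of $h_i$, then $\Gamma(q_1,\ldots,q_c)$ has degree at most $d$.
\end{enumerate}
\end{lem}

\section{Containers}

A \emph{partial word} is a function with values in $\F\cup\{*\}$. This section proves the following lemma.

\begin{lem}[Containers]\label{lem:containers}
Let $d/n\to\alpha$ with $0<\alpha<(p-1)/2$, and let $0<\eps<1$. For all large $n$ and every $g:\F^n\to\F$, there is a family $\calS$ of at most $p^{\eps D}$ partial words on $\F^n$ such that every $f\in\calP_d(\F^n)$ satisfies, for some $\varphi\in\calS$,
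\begin{align}
\Pr_x\big[\varphi(x)\notin\{*,f(x)\}\big]&\le\eps,\label{eq:c1}\\
\Pr_x\big[\varphi(x)=*,\ f(x)\ne g(x)\big]&\ge(1-1/p)\,\Pr_x[\varphi(x)=*]-\eps.\label{eq:c2}
\end{align}
\end{lem}

We begin with a local statement that does not involve polynomials. Call a random function $X:\F^k\to\F$ \emph{invariant} if its law is unchanged by composition with any invertible affine map. For $1\le j\le k$ let $\eta_j$ be the entropy of $X(y)$ given the values of $X$ at the other points of a $j$-dimensional affine subspace through $y$. By invariance, $\eta_j$ depends on neither $y$ nor the subspace. We have $1\ge\eta_1\ge\eta_2\ge\cdots\ge0$.

Given $m,b\ge1$, put $k=(p^m-1)b$. Split the $k$ coordinates into blocks of size $b$, indexed by the nonzero vectors $u\in\F^m$. Let $Z\subseteq\F^k$ be the set of points that vanish on at least one whole block.

\begin{lem}\label{lem:local}
Let $X:\F^k\to\F$ be invariant, with $\eta_m-\eta_k\le\theta$. Let $C$ be a linear space of functions $\F^k\to\F$ that vanish on $Z$, with $\dim C\le\theta p^k$. For every $\xi>0$ there is a partial word $\psi$ on $\F^k$, which is a function of the coset $X+C$, such that for an independent uniform $y\in\F^k$,
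\begin{align*}
\Pr\big[\psi(y)\notin\{*,X(y)\}\big]&\le p\sqrt{\theta\ln p}\,/\,\xi,\\
\Pr\big[\psi(y)=*,\ X(y)\ne0\big]&\ge(1-1/p)\,\Pr[\psi(y)=*]-\xi.
\end{align*}
\end{lem}

\begin{proof}
Write $X_Z$ for the restriction of $X$ to $Z$. It is a function of $X+C$.

\begin{clm}\label{clm:flat}
If $y\notin Z$, then $H(X(y)\mid X_Z)\le\eta_m$.
\end{clm}
\begin{proof}
For each nonzero $u\in\F^m$ choose a linear functional $\lambda_u$ on $\F^m$ with $\lambda_u(u)=1$. Let $y^{(u)}\ne0$ be block $u$ of $y$. Define a linear map $L:\F^m\to\F^k$ by letting block $u$ of $L(v)$ be $-\lambda_u(v)y^{(u)}$. For $u\ne0$, block $u$ of $y+L(u)$ vanishes. So $y+L(u)\in Z$, and in particular $L(u)\ne0$. Thus $y+L(\F^m)$ is an $m$-dimensional affine subspace whose points other than $y$ all lie in $Z$.
\end{proof}

Let $X'$ be a conditionally independent copy of $X$ given the coset $X+C$, and put $c=X'-X\in C$. Then $X'_Z=X_Z$, and the pair $(X,X')$ is exchangeable. Each term in the chain rule for $H(X\mid X_Z)$ is at least $\eta_k$. Therefore
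$$\sum_{y\notin Z}H(X(y)\mid X_Z,c)\ \ge\ H(X\mid X_Z,c)\ \ge\ H(X\mid X_Z)-\dim C\ \ge\ (p^k-|Z|)\,\eta_k-\theta p^k.$$
Subtract this from the sum of the bounds in Claim~\ref{clm:flat}. The points of $Z$ carry no conditional information, so we obtain
\begin{equation}\label{eq:info}
\E_y\,I(X(y);c\mid X_Z)\le2\theta .
\end{equation}
By exchangeability, the same bound holds with $X'(y)$ in place of $X(y)$.

Let $\pi_y$ be the law of $X(y)$ given $X_Z$. It is also the law of $X'(y)$ given $X_Z$. Let $\mu_y$ be the law of $X(y)$ given $(X_Z,c)$. The law of $X'(y)$ given $(X_Z,c)$ is then the translate $\mu_y+c(y)$. By \eqref{eq:info}, Pinsker's inequality and Jensen's inequality, each of $\TV(\mu_y,\pi_y)$ and $\TV(\mu_y+c(y),\pi_y)$ has expectation at most $\sqrt{\theta\ln p}$. Hence
\begin{equation}\label{eq:shift}
\E\,\TV(\pi_y,\pi_y+c(y))\le2\sqrt{\theta\ln p}.
\end{equation}

Let $\upsilon$ be the uniform law on $\F$. Since $p$ is prime, for every law $\pi$ and every $a\ne0$ we have $\upsilon=\frac1p\sum_{i=0}^{p-1}(\pi+ia)$. By the triangle inequality,
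\begin{equation}\label{eq:prime}
\TV(\pi,\upsilon)\le\frac p2\,\TV(\pi,\pi+a).
\end{equation}
Set $\psi(y)=*$ if $\TV(\pi_y,\upsilon)\le\xi$. Otherwise let $\psi(y)$ be a most likely value of $X(y)$ given $X+C$. The second assertion of the lemma follows by conditioning on $X_Z$.

For the first, note that every probability vector $(q_a)$ satisfies $1-\max_aq_a\le1-\sum_aq_a^2$. Conditioning on $X+C$ therefore gives
$$\Pr\big[\psi(y)\notin\{*,X(y)\}\big]\le\Pr\big[\psi(y)\ne*,\ c(y)\ne0\big].$$
On the event on the right, \eqref{eq:prime} shows that $\TV(\pi_y,\pi_y+c(y))>2\xi/p$. Now apply Markov's inequality to \eqref{eq:shift}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:containers}]
\emph{Choice of scales.} Put $\xi=\eps^2/8$, and choose $\theta>0$ with $p\sqrt{\theta\ln p}/\xi\le\xi$. Fix $\beta$ with $\alpha<\beta<(p-1)/2$.

Given $m$, $b$ and $k=(p^m-1)b$, call $a\in\{0,\ldots,p-1\}^k$ \emph{typical} if $|a|\le\beta k$ and $a$ is nonzero on every block. Let $C$ be the span of the monomials $y^a$ with $a$ typical. They all vanish on $Z$. As $b\to\infty$ with $m$ fixed, the law of large numbers shows that the typical vectors have $\nu_\alpha^k$-measure tending to $1$, and uniform measure tending to $0$. So we can choose $b=b(m)$ such that
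$$\nu_\alpha^k(\text{not typical})\le\eps/4\qquad\text{and}\qquad\dim C\le\theta p^k.$$
Let $m_0=1$ and $m_{i+1}=(p^{m_i}-1)\,b(m_i)$, and let $T=\lceil1/\theta\rceil$. These numbers depend only on $p,\alpha,\eps$. By Lemma~\ref{lem:digits}, the following holds for all large $n$ and each pair $(m,k)=(m_i,m_{i+1})$ with $i<T$:
\begin{equation}\label{eq:cheap}
\big|\{a\in M(n,d):(a_1,\ldots,a_k)\text{ is not typical}\}\big|\le\eps D/2 .
\end{equation}

\emph{Covering part of a set.} Let $\mathcal F\subseteq\calP_d(\F^n)$ be nonempty. Let $f$ be uniform in $\mathcal F$, and let $A$ be an independent uniform invertible affine map of $\F^n$. The random function $Y=(f-g)\circ A$ is invariant. Its numbers $\eta_j$ are nonincreasing and lie in $[0,1]$. So $\eta_m-\eta_k\le\theta$ for some pair $(m,k)=(m_i,m_{i+1})$ with $i<T$.

Write points of $\F^n$ as $(y,z)$ with $y\in\F^k$. For each $z$, the function $Y(\cdot,z)$ is invariant and has the same numbers $\eta_m,\eta_k$. Lemma~\ref{lem:local} gives a partial word $\psi_z$ that is a function of $Y(\cdot,z)+C$. Define $\varphi$ at the point $x=A(y,z)$ to be $*$ if $\psi_z(y)=*$, and $g(x)+\psi_z(y)$ otherwise.

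The polynomial $f\circ A$ has degree at most $d$. Its monomials whose first $k$ exponents are typical restrict to members of $C$ on every slice. So once $A$ is fixed, $\varphi$ depends only on the other coefficients of $f\circ A$. By \eqref{eq:cheap}, it takes at most $p^{\eps D/2}$ values.

Consider the following two functions of $(f,A)$:
$$\Delta_1=\Pr_x[\varphi(x)\notin\{*,f(x)\}],\qquad\Delta_2=(1-1/p)\Pr_x[\varphi(x)=*]-\Pr_x[\varphi(x)=*,\ f(x)\ne g(x)].$$
By Lemma~\ref{lem:local}, both have expectation at most $\xi$. Also $\Delta_1\ge0$ and $\Delta_2\ge-1$. Markov's inequality gives
$$\Pr[\Delta_1>\eps]\le\eps/8,\qquad\Pr[\Delta_2>\eps]\le\frac{1+\xi}{1+\eps}\le1-\eps/4 .$$
Hence, for some fixed $A$, at least an $\eps/8$ fraction of $\mathcal F$ satisfies \eqref{eq:c1} and \eqref{eq:c2}, using at most $p^{\eps D/2}$ partial words.

\emph{Iteration.} Start with $\mathcal F=\calP_d(\F^n)$. Remove the polynomials just covered, and repeat. Nothing is left after $O(D/\eps)$ rounds. For large $n$, the total number of partial words is at most $p^{\eps D}$.
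\end{proof}

\section{Proof of Theorem~\ref{THM:linear}}

The lower bound on $W$ follows from Lemmas~\ref{lem:lower} and~\ref{lem:digits}, since $n=o(D)$. It remains to show that $\log\ell(n,d,\rho)\le(\Phi_\alpha(\sigma)+o(1))D$.

\subsection{The case $\alpha<(p-1)/2$}

We first count the codewords in one container.

\begin{lem}\label{lem:robust}
Let $\varphi$ be a partial word on $\F^n$ with at most $\tau N$ stars. Let $0<\eps\le1/8$, $\lambda>0$ and $m=\lceil4D/\lambda\rceil$. The number of $f\in\calP_d(\F^n)$ that satisfy \eqref{eq:c1} is at most $2\,p^{K(n,d,\tau+\lambda)+H_p(4\eps)m}$.
\end{lem}
\begin{proof}
Choose $x_1,\ldots,x_m\in\F^n$ uniformly and independently. Let $V_i$ be the space of codewords that vanish at every $x_j$ with $j\le i$ and $\varphi(x_j)\ne*$. Let $\zeta_i$ be the fraction of points $x\in\F^n$ with $x\in\supp(V_i)$ and $\varphi(x)\ne*$.

Given $x_1,\ldots,x_i$, the probability that $\dim V_{i+1}<\dim V_i$ is $\zeta_i$. So $\sum_{i<m}\E\zeta_i\le D$. Since the $\zeta_i$ are nonincreasing, $\E\zeta_m\le\lambda/4$. Thus $\zeta_m\le\lambda$ with probability at least $3/4$, and in that case $\dim V_m\le K(n,d,\tau+\lambda)$.

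For each $f$ satisfying \eqref{eq:c1}, with probability at least $3/4$ there are at most $4\eps m$ indices $j$ with $\varphi(x_j)\notin\{*,f(x_j)\}$. So some choice of points has $\zeta_m\le\lambda$ and has this second property for at least half of the $f$. Each of these $f$ is determined modulo $V_m$ by the differences $f(x_j)-\varphi(x_j)$, which we take to be $0$ at stars. These form a vector in $\F^m$ with at most $4\eps m$ nonzero entries. There are at most $p^{H_p(4\eps)m}$ such vectors.
\end{proof}

Fix $g$, and take $\calS$ from Lemma~\ref{lem:containers}. If $\dist(f,g)\le\rho$, then by \eqref{eq:c2} the partial word assigned to $f$ has at most $(\sigma+2\eps)N$ stars. Lemmas~\ref{lem:robust} and~\ref{lem:digits} now give
$$\limsup_{n\to\infty}\frac{\log\ell(n,d,\rho)}{D}\le\eps+\Phi_\alpha(\sigma+2\eps+\lambda)+\frac{4H_p(4\eps)}{\lambda}.$$
Let $\eps\to0$ and then $\lambda\to0$. Since $\Phi_\alpha$ is continuous, this proves the upper bound.

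\subsection{The case $\alpha=(p-1)/2$}

In this case the known method for constant rate applies. The first half of the next proof is Samorodnitsky's inequality for linear codes \cite{Sam2,HSS}; see \cite{AHO} for general alphabets. The second half is the argument of \cite{KKM}. We give the details because we need an error $o(D)$ rather than $o(N)$.

We use the sharp threshold inequality \cite{Tal,FK,Ros}. Consider an increasing event on $M\ge2$ independent bits, each equal to $1$ with probability $u\in(0,1)$. If the event is invariant under a transitive permutation group, then its probability $\mu(u)$ satisfies
\begin{equation}\label{eq:threshold}
\mu'(u)\ge\frac{c_0\ln M}{u\ln(2/u)}\,\mu(u)(1-\mu(u)),
\end{equation}
where $c_0>0$ is an absolute constant.

\begin{lem}\label{lem:erasure}
Write $R=R(n,d)$, and suppose that $\log(1/R)=o(n)$. Then, uniformly for $0\le\lambda<1$,
$$\log\ell(n,d,\rho)\le\rho N\log\frac{p-1}{p^{1-\lambda}-1}+\max(R-\lambda,0)N+o(D).$$
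\end{lem}
\begin{proof}
Let $S_u\subseteq\F^n$ contain each point independently with probability $u$. Let $r(S)$ be the dimension of the space of codewords that vanish on $S$. Define $w\in[0,1)$ by $(1-w)p+w=p^{1-\lambda}$, so that $1-w=(p^{1-\lambda}-1)/(p-1)$. For every $g$,
$$\sum_{f\in\calP_d(\F^n)}(1-w)^{N\dist(f,g)}=\E\,\big|\{f\in\calP_d(\F^n):f=g\text{ on }S_w\}\big|\le\E\,p^{r(S_w)}.$$

We claim that $\log\E\,p^{r(S_w)}\le\E\,r(S_\lambda)$. This holds for every set function with $r(S)-1\le r(S\cup\{x\})\le r(S)$, by induction on the size of the ground set. Fix a point $x$. Let $E_0$ and $E_1$ be the expectations of $p^{r(S_w)}$ given $x\notin S_w$ and given $x\in S_w$. Then $E_0=p^vE_1$ for some $v\in[0,1]$. The function $v\mapsto\log((1-w)p^v+w)$ is convex, and takes the values $0$ and $1-\lambda$ at $0$ and $1$. Hence
$$\log((1-w)E_0+wE_1)\le(1-\lambda)\log E_0+\lambda\log E_1,$$
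and the induction hypothesis applies to $E_0$ and $E_1$. This proves the claim. It gives $\log\ell\le\rho N\log\frac1{1-w}+\E\,r(S_\lambda)$.

Let $\chi(u)$ be the probability that some codeword vanishes on $S_u\setminus\{0\}$ but not at $0$. By translation invariance, $\frac{d}{du}\E\,r(S_u)=-N\chi(u)$. Therefore $\E\,r(S_\lambda)=N\int_\lambda^1\chi$ and $\int_0^1\chi=R$. Since $\chi\le1$, it suffices to prove that $\int_R^1\chi=o(R)$.

Fix $\eps>0$ and put $u_0=(1+\eps)R$. The interval from $R$ to $u_0$ contributes at most $\eps R$, so we may assume $u_0<1$. As $\chi$ is nonincreasing, $\chi(u_0)\le R/u_0=1/(1+\eps)$. The event that defines $1-\chi$ is increasing. It is invariant under $GL_n(\F)$, which is transitive on the $N-1$ nonzero points. So \eqref{eq:threshold} gives, for $u\ge u_0$,
$$\frac{d}{du}\ln\frac{\chi(u)}{1-\chi(u)}\le-\frac Lu,\qquad L=\frac{c_0\ln(N-1)}{\ln(2/R)}\to\infty .$$
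It follows that $\chi(u)\le\eps^{-1}(u/u_0)^{-L}$, and so $\int_{u_0}^1\chi\le u_0/(\eps(L-1))=o(R)$. Since $\eps$ was arbitrary, the lemma follows.
\end{proof}

When $\alpha=(p-1)/2$, the hypothesis of Lemma~\ref{lem:erasure} holds by Lemma~\ref{lem:digits}. Take $\lambda=R\to0$. Then $\log\frac{p-1}{p^{1-R}-1}=(1+o(1))\frac{pR}{p-1}$, and hence $\log\ell\le(\sigma+o(1))D$. Since $\Phi_\alpha(\sigma)=\sigma$, the proof of Theorem~\ref{THM:linear} is complete.

\section{Proof of Theorem~\ref{THM:sub}}

Write $s=d-e\ge1$. We begin with the lower bounds. By Lemma~\ref{lem:kappa}, for some $n_0$ there are linearly independent $P_1,\ldots,P_\kappa\in\calP_e(\F^{n_0})$ whose span has support of density at most $\sigma$. Put $n_1=n_0+\kappa$. For $n\ge n_1$, consider the polynomials
\begin{equation}\label{eq:example}
\sum_{i=1}^\kappa P_i(x_1,\ldots,x_{n_0})\,\big(x_{n_0+i}+Q_i(x_{n_1+1},\ldots,x_n)\big),\qquad\deg Q_i\le s.
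\end{equation}
They are distinct, and they have degree at most $d$ and weight at most $(1-1/p)\sigma=\rho$. Therefore
$$\log W(n,d,\rho)\ge\kappa D(n-n_1,s)\ge\kappa D(n,s)-\kappa n_1D(n,s-1).$$
This proves the lower bounds in (a) and (b). The cases $n<n_1$ are absorbed in the constant $C$.

\subsection{Constant degree}

\begin{lem}\label{lem:constant}
Fix $d=e+s$ with $s\ge1$. Then $\log\ell(n,d,\rho)=O(n^s)$. If $s\ge s_0$, then $\log\ell(n,d,\rho)\le\kappa D(n,s)+O(n^{s-1})$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:kappa}, we can choose $\eps>0$ so that $\rho'=\rho+2\eps$ has the same $e$ and $\kappa$ as $\rho$. In particular,
\begin{equation}\label{eq:rhoprime}
\rho'<(1-1/p)\,\de(e-1).
\end{equation}

We first set up the decomposition of \cite[Section 4]{BL}. Fix $g$, and take $r$ from Lemma~\ref{lem:equi}. Take $\calH_0$ from Lemma~\ref{lem:weak}, discarding constant terms and zero members. Apply Lemma~\ref{lem:reg} to $\calH_0$, with a nondecreasing rank function $r_1$ that satisfies $r_1(c)\ge r(C_r(c+1))+C_r(c+1)+1$. This gives a tuple $\calH'$ that depends only on $g$.

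Let $f\in\calP_d(\F^n)$ satisfy $\dist(f,g)\le\rho$. Adjoin $f-f(0)$ to $\calH'$, unless it is zero, and apply Lemma~\ref{lem:reg} with the function $r$. We obtain a tuple $(\calH',\calH)$, with $\calH=(h_1,\ldots,h_c)$, whose length is bounded in terms of $p,d,\eps$ and to which Lemma~\ref{lem:equi} applies. There are functions $\Gamma$ and $G$, with values in $\F$, such that
$$f=\Gamma(\calH',\calH)\qquad\text{and}\qquad\dist(f,G(\calH'))\le\rho+\eps .$$
Now replace a member $h_i$ of $\calH$ by $ph_i$, deleting it if $ph_i=0$, whenever $f$ remains a function of the resulting tuple. Repeat until this is no longer possible, and redefine $\Gamma$ accordingly. The rank does not decrease, so Lemma~\ref{lem:equi} still applies. Note that the number of possibilities for $\Gamma$ is bounded independently of $n$.

Let $I\subseteq\{1,\ldots,c\}$. For $w\in\F^I$, let $\calH(x)+w$ denote the result of adding $w_i$ to $h_i(x)$ for each $i\in I$. Define
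$$F(x,w)=\Gamma(\calH'(x),\calH(x)+w)=\sum_{a\in\{0,\ldots,p-1\}^I}F_a(x)\,w^a .$$

\begin{clm}\label{clm:shift}
Suppose that $\deg h_i\ge j\ge1$ for all $i\in I$. Then $\deg F_a\le d-j|a|$ whenever $F_a\ne0$, and
\begin{equation}\label{eq:Fclose}
\Pr_{x,w}\big[F(x,w)\ne G(\calH'(x))\big]\le\rho'.
\end{equation}
If $F$ has total degree $b\ge1$ in $w$, then $\rho'\ge\de(d-jb)\,\de(b)\ge\de(d-(j-1)b)$.
\end{clm}
\begin{proof}
Substitute $w_i=z_{i,1}\cdots z_{i,j}$, where the $z_{i,l}$ are new variables. The polynomial $h_i(x)+z_{i,1}\cdots z_{i,j}$ has the same degree and depth as $h_i$. By part 2 of Lemma~\ref{lem:equi},
$$\sum_aF_a(x)\prod_{i\in I}(z_{i,1}\cdots z_{i,j})^{a_i}$$
has degree at most $d$. Different $a$ give different monomials in $z$, with all exponents less than $p$. This proves the degree bound.

By part 1 of Lemma~\ref{lem:equi}, both $(\calH'(x),\calH(x))$ and $(\calH'(x),\calH(x)+w)$ are within $\eps/2$ of uniform. So their laws are within $\eps$ of each other, which gives \eqref{eq:Fclose}.

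Finally, choose $a$ with $|a|=b$ and $F_a\ne0$. We have $F_a(x)\ne0$ for at least a $\de(d-jb)$ fraction of the points $x$. For each of them, $w\mapsto F(x,w)-G(\calH'(x))$ is a nonzero polynomial of degree $b$, and so it has weight at least $\de(b)$. Now use \eqref{eq:Fclose} and \eqref{eq:submult}.
\end{proof}

\emph{Every $h_i$ has degree at most $s$.} Suppose that $\deg h_i\ge s+1$. Apply Claim~\ref{clm:shift} with $I=\{i\}$ and $j=s+1$, and let $b$ be the degree of $F$ in $w$. If $b=1$, then $\rho'\ge\de(e-1)(1-1/p)$. If $b\ge2$, then $\rho'\ge\de(d-sb)\ge\de(e-1)$. Both contradict \eqref{eq:rhoprime}.

So $F(x,w)=f(x)$ for all $x$ and $w$. Suppose that two points give the same values to $ph_i$ and to all the other members of $(\calH',\calH)$. Their values of $h_i$ then differ by an element of $\F$, so $f$ agrees on them. Thus $h_i$ could have been replaced by $ph_i$, a contradiction.

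By \eqref{eq:nonclassical}, there are $p^{O(n^s)}$ possibilities for $\calH$. This proves the first assertion of the lemma.

\emph{The dependence on the members of degree $s$ is affine.} Assume now that $s\ge s_0$. Apply Claim~\ref{clm:shift} with $I=\{i:\deg h_i=s\}$ and $j=s$. If $b\ge2$, then
$$\rho'\ge\de(d-2s+2)=\de(e-s+2).$$
For $s\ge3$ the right side is at least $\de(e-1)$. For $s=p=2$ it equals $(1-1/p)\de(e-1)$. Both contradict \eqref{eq:rhoprime}. Hence
$$F(x,w)=f(x)+\sum_{i\in I}w_iF_i(x),\qquad\deg F_i\le e .$$
Let $V$ be the span of the $F_i$. For $x\in\supp(V)$, the value $F(x,w)$ is uniform as $w$ varies. So \eqref{eq:Fclose} gives $(1-1/p)|\supp(V)|\le\rho'N$. By Lemma~\ref{lem:kappa}, applied at the radius $\rho'$, we have $\dim V\le\kappa$.

\emph{Counting.} For $i\in I$ write $h_i=h_i^0+Q_i$, where $Q_i\in\calP_s(\F^n)$ consists of the terms of \eqref{eq:nonclassical} with $k=0$. Let $\calH^0$ be $\calH$ with $h_i$ replaced by $h_i^0$ for each $i\in I$. Every monomial that occurs in $\calH^0$ has $|a|\le s-1$. So there are $p^{O(n^{s-1})}$ possibilities for the data $(\Gamma,I,\calH^0)$. For all $x$ and $w$,
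$$\Gamma(\calH'(x),\calH^0(x)+w)=F(x,w-Q(x))=\Big(f(x)-\sum_{i\in I}Q_i(x)F_i(x)\Big)+\sum_{i\in I}w_iF_i(x),$$
where $Q=(Q_i)_{i\in I}$. Hence these data determine each $F_i$, and also $f_0=f-\sum_iQ_iF_i$. The polynomial $f$ lies in $f_0$ plus the span of $V\cdot\calP_s(\F^n)$, and this span has dimension at most $\kappa D(n,s)$.
\end{proof}

Lemma~\ref{lem:constant} completes the proof of part (a).

\subsection{From constant degree to all degrees}

Let $d\ge e+s_0$, and put $J=e+s_0+p-2$. Identify $\F$ with $\{0,\ldots,p-1\}$. A \emph{slice} is a set $\F^m\times\{u\}\subseteq\F^n$ with $u\in\F^{n-m}$. Its \emph{dimension} is $m_u=m$, and its \emph{degree} is $j_u=d-|u|$.

Start with the slice $\F^n$. Whenever a slice has positive dimension and degree greater than $J$, split it into $p$ slices by fixing its last free coordinate. This ends in a partition $\Pi$ of $\F^n$. Every slice in $\Pi$ has $j_u\ge e+s_0$, and has $j_u\le J$ or $m_u=0$. Sorting exponent vectors according to the slice that contains them gives
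\begin{equation}\label{eq:partition}
\sum_{u\in\Pi}D(m_u,j_u-i)=D(n,d-i)\qquad\text{for }i=e,\ e+1 .
\end{equation}

\begin{lem}\label{lem:slices}
For every $\eps>0$, \ $\log\ell(n,d,\rho)\le\sum_{u\in\Pi}\big(\log\ell(m_u,j_u,\rho+\eps)+1+\frac1{4\eps^2}\big)$.
\end{lem}
\begin{proof}
Order $\Pi$ lexicographically, with the last coordinate most significant. A polynomial of degree at most $j$ that vanishes for $x_m=0,\ldots,i-1$ is divisible by $\prod_{l<i}(x_m-l)$. So its restriction to $x_m=i$ has degree at most $j-i$. Apply this along the sequence of splits that leads to $u$. It shows that a member of $\calP_d(\F^n)$ that vanishes on all slices before $u$ has degree at most $j_u$ on $u$. By linearity, the values of any codeword on the earlier slices confine its restriction to $u$ to one coset of $\calP_{j_u}(\F^{m_u})$.

Let $f$ be uniform on a largest list of radius $\rho$, with center $g$. Let $A$ be an independent uniform invertible affine map. By the chain rule,
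$$\log\ell(n,d,\rho)=H(f\circ A\mid A)=\sum_{u\in\Pi}H\big((f\circ A)|_u\ \big|\ A,\ f\circ A\text{ on the earlier slices}\big).$$
Let $B_u$ be the event that $f\circ A$ and $g\circ A$ differ on more than a $\rho+\eps$ fraction of the slice $u$. The map $A$ sends two distinct points to a uniform pair of distinct points. So Chebyshev's inequality gives $\Pr[B_u]\le p^{-m_u}/(4\eps^2)$.

Revealing whether $B_u$ occurs costs entropy at most $1$. If it does not occur, there are at most $\ell(m_u,j_u,\rho+\eps)$ possibilities for $(f\circ A)|_u$. If it does, the remaining entropy is at most $p^{m_u}$, which contributes at most $1/(4\eps^2)$ on average.
\end{proof}

Choose $\eps$ so that $\rho+\eps$ has the same $e$ and $\kappa$ as $\rho$. Apply Lemma~\ref{lem:constant}, at the radius $\rho+\eps$, to the finitely many degrees $e+s_0\le j\le J$. It gives a constant $C=C(p,\rho)$ such that
$$\log\ell(m,j,\rho+\eps)+1+\frac1{4\eps^2}\le\kappa D(m,j-e)+C\cdot D(m,j-e-1)$$
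for these $j$ and all $m\ge0$. After increasing $C$, this also holds for $m=0$ and every $j\ge e+s_0$, because then $\log\ell\le1$ and $D(0,j-e-1)=1$. Sum over $\Pi$, using Lemma~\ref{lem:slices} and \eqref{eq:partition}. This proves part (b).

\section{Proofs of Theorems~\ref{THM:main} and~\ref{THM:rate}}

\begin{proof}[Proof of Theorem~\ref{THM:main}]
It suffices to consider subsequences along which $d/n$ has a limit $\alpha$. Since the rate tends to zero, the law of large numbers gives $\alpha\le(p-1)/2$. If $\alpha>0$, the result follows from Theorem~\ref{THM:linear} and Lemma~\ref{lem:digits}, because $\Phi_\alpha(\sigma)>0$.

Let $\alpha=0$ and $s=d-e\ge2$. A monomial of degree less than $s$ can be multiplied by at least $n-s$ new variables, and each product arises in at most $s$ ways. So $D(n,s-1)\le sD(n,s)/(n-s)=o(D(n,s))$. By Theorem~\ref{THM:sub}(b), both $\log W$ and $\log\ell$ equal $(\kappa+o(1))D(n,s)$.

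The same is true of $K(n,d,\sigma)$. The polynomials $\sum_iP_iQ_i$, with $P_i$ and $Q_i$ as in \eqref{eq:example}, show that $K\ge\kappa D(n-n_1,s)=(\kappa-o(1))D(n,s)$. Lemma~\ref{lem:lower} shows that $K\le\log W+n+1$, and $n=o(D(n,s))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:rate}]
Let $u_*=1-p^{R-1}$, and let $\Psi(\rho)$ be the claimed limit of $N^{-1}\log\ell$. Lemma~\ref{lem:erasure}, with $\lambda=1+\log(1-u)\in(0,R]$, gives
$$\limsup N^{-1}\log\ell\le\rho\log\frac{(p-1)(1-u)}{u}+R-1-\log(1-u)=\Psi(\rho).$$
The equality is checked directly in the two cases $u=\rho$ and $u=u_*$. Extend $\Psi$ by $\Psi(0)=0$, and by $\Psi(v)=R$ for $v\ge1-1/p$. Then $\Psi$ is continuous and concave. It is linear on $[0,u_*]$, and equals $H_p-1+R$ on $[u_*,1-1/p]$. The upper bound holds at every radius in $[0,1]$.

For the lower bound, fix $v\in(u_*,1-1/p)$, and put $\theta=v/((p-1)(1-v))<1$. The function $f\mapsto\theta^{N\wt(f)}$, on the space of all words, has nonnegative Fourier coefficients. So its average over a linear code is at least its average over all words. This gives
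$$\sum_{f\in\calP_d(\F^n)}\theta^{N\wt(f)}\ge p^{D-N}(1+(p-1)\theta)^N=p^{(\Psi(v)+v\log\theta+o(1))N}.$$
The function $w\mapsto\Psi(w)+w\log\theta$ has its unique maximum at $w=v$. Fix $\eps>0$, and apply the upper bound on a fine finite grid of radii. It shows that codewords with weight outside $(v-\eps,v+\eps)$ contribute a vanishing fraction of the sum. Hence
$$\log W(n,d,v+\eps)\ge(\Psi(v)+\eps\log\theta-o(1))N.$$
Taking $v=\rho-\eps$ and letting $\eps\to0$ proves the theorem for $\rho>u_*$.

Now let $\rho\le u_*$. Fix $v\in(u_*,1-1/p)$ and an integer $k$, and choose $j=\lfloor p^k\rho/v\rfloor$ points of $\F^k$. The indicator of a point of $\F^k$ has degree $k(p-1)$. Multiply each of the $j$ indicators by a word of weight at most $v$ in $\RM(n-k,d-k(p-1))$, in the remaining variables, and add the products. This gives distinct words of $\RM(n,d)$ of weight at most $\rho$. By the central limit theorem, the rate of the smaller code also tends to $R$. So the case already proved yields $\log W(n,d,\rho)\ge(jp^{-k}\Psi(v)-o(1))N$. Let $k\to\infty$, and then let $v$ decrease to $u_*$.
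\end{proof}

\section{Open Problems}

Our theorems are for prime fields. In the container lemma, primality enters through \eqref{eq:prime}; over other fields a value could instead be uniform on a coset of a proper additive subgroup. We expect Theorem~\ref{THM:main} to hold over every finite field.

We have kept the radius fixed. The scales in Lemma~\ref{lem:containers} grow like a tower, and the constant in Theorem~\ref{THM:sub} comes from the regularity lemma. It would be good to have effective error terms, which would allow $\rho$ to tend to $0$ or to $1-1/p$ at a useful speed.

Finally, for degrees $d<e+s_0$ and radii $\rho\ge\de(d)$, we know $\log\ell$ only up to a constant factor. The example after Theorem~\ref{THM:main} shows that subcodes need not be extremal there, and we do not know the leading constant.

\end{document}
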